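\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Lop}{\mathfrak L}
\newcommand{\Rop}{\mathfrak R}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Dif}{\mathrm D}
\newcommand{\Id}{\mathrm{Id}}
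\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\aver}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Uniform hyperbolicity of typical whiskered tori]{On the uniform hyperbolicity of whiskered tori in typical quasi-periodic Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
KAM theorems for whiskered tori assume that the normal dynamics is uniformly hyperbolic. We prove that in typical analytic Hamiltonian systems, autonomous or quasi-periodic, this follows from the non-vanishing of the normal Lyapunov exponents. For a residual and prevalent set of perturbations of any finite-parameter family, every analytic Diophantine torus of dimension at least three with non-zero normal exponents is uniformly whiskered. For two-dimensional tori of given frequency the same holds in one-parameter families, and a non-uniformly whiskered two-dimensional response torus survives on a manifold whose codimension is twice Avila's acceleration. It follows that a typical torus with rank one whiskers cannot remain analytic when its bundles merge with non-zero exponents. The proofs rest on a description of the cohomological operator of an analytic quasi-periodic cocycle without zero exponents: its range is closed, and its codimension is zero, twice the acceleration, or infinite.
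\end{abstract}

\maketitle

\section{Introduction}

Consider an invariant torus of a Hamiltonian system whose normal Lyapunov exponents are all different from zero. Is it a torus to which KAM theory applies? The persistence of whiskered tori was established by Graff and Zehnder \cite{Graff,Zehnder}. The parameterization method \cite{LGJV} later produced {\em a-posteriori} theorems, which are valid far from integrability and can be checked by a computer; see \cite{HL06a} for quasi-periodically forced maps and \cite{FLS} for autonomous Hamiltonians. Fern\'andez-Mora, Haro and Mondelo \cite{FHM} obtained such a theorem for quasi-periodic Hamiltonians, using flow maps to remove one angle. All these results ask for more than non-zero exponents. The stable and unstable bundles must be continuous and transversal.

The difference is substantial. Since the work of Herman \cite{Herman} it is known that analytic quasi-periodic cocycles can have non-zero exponents without being uniformly hyperbolic, and this cannot be avoided in one-parameter families of cocycles. It is also the situation in which numerical continuations of tori have been seen to end. Haro and de la Llave \cite{HL06b,HL07} found a breakdown scenario in which the invariant bundles merge while the exponents stay apart; see also \cite{FH15}. Scaling laws for this scenario have been proved for classes of linear cocycles \cite{BS,FT}. These results do not decide whether the torus itself is lost, or whether it continues as a non-uniformly hyperbolic torus that a finer KAM theory would capture. Ma\~n\'e's theorem that persistent manifolds are normally hyperbolic \cite{Mane} does not decide it either. It concerns persistence under all $C^1$ perturbations, and normally elliptic tori, which fail that test, survive for large sets of analytic perturbations.

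In this paper we answer the question for analytic tori. Theorem \ref{thm:main} states that, after a typical analytic perturbation, a family of Hamiltonians with any finite number of parameters has no non-uniformly whiskered Diophantine torus of dimension three or more. For two-dimensional tori of a given frequency this holds with one parameter, and it can fail with three. For a typical single Hamiltonian and a given frequency, the twist condition holds as well. In this sense the non-degeneracy hypotheses of \cite{FLS,FHM} are satisfied by every torus with non-zero normal exponents, and bundle merging is a true breakdown of the analytic torus (Corollary \ref{cor:breakdown}). The Hamiltonian need not be close to integrable, and the whiskers may have any rank. We make no claim about tori of finite smoothness or about tori with further zero exponents.

The reason is not that the normal cocycle becomes uniformly hyperbolic under perturbation. Rather, a non-uniformly hyperbolic cocycle imposes linear conditions on the perturbations that keep the torus analytic. Theorem \ref{thm:linear} counts these conditions. It is an analytic counterpart of Mather's characterization of hyperbolicity \cite{Mather}, in which an arbitrary loss of domain is allowed. With one frequency the count is twice the acceleration of Avila \cite{Avila,AJS}. For Schr\"odinger cocycles this corresponds, under Aubry duality, to the number of neutral directions of the dual operator, determined by Ge, Jitomirskaya, You and Zhou \cite{GJYZ}; see also \cite{HP,LWYZ}. With several frequencies the one-frequency theory is not available, and we show by a different argument that there are infinitely many conditions. To our knowledge, this case and the consequences for invariant tori are new.

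The paper is organized as follows. Section \ref{sec:setting} fixes the setting and the meaning of the word typical. Section \ref{sec:tori} introduces the normal cocycle and states the main results. Section \ref{sec:linear} contains the theory for linear cocycles, and Section \ref{sec:lineq} applies it to the linearized invariance equation. The proofs of the main results are completed in Section \ref{sec:proofs}.

\section{Setting}\label{sec:setting}

\subsection{Basic notation}
Let $\TT^D=\RR^D/\ZZ^D$, and let $\TT^D_\rho$ be the strip $\max_j|\mathrm{Im}\,\vt_j|<\rho$. We write $\norm{f}_\rho$ for the supremum of the Euclidean norm $|f|$ on $\TT^D_\rho$, $\norm f_0$ for the supremum on $\TT^D$, and $\aver f$ for the average. The real Banach space of bounded holomorphic maps on $\TT^D_\rho$ that are real on $\TT^D$ is denoted by $\cA_\rho$, whatever the number of components. The three lines theorem gives
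\begin{equation}\label{eq:three}
\norm f_\rho\le\norm f_0^{1-\rho/\sigma}\norm f_\sigma^{\rho/\sigma},\qquad 0<\rho<\sigma .
\end{equation}
The letter $C$ denotes constants that may change from line to line.

\subsection{Symplectic setting}
Let $U\subset\RR^{2n}$ be open and let $a:U\to\RR^{2n}$ be real-analytic, with $\Omega=\Dif a^\top-\Dif a$ invertible. Fix $\alpha\in\RR^\ell$, where $\ell=0$ is the autonomous case. A real-analytic Hamiltonian $H:U\times\TT^\ell\to\RR$ defines the system
\[
\dot z=X_H(z,\vp):=\Omega(z)^{-1}\Dif_zH(z,\vp)^\top,\qquad\dot\vp=\alpha .
\]
The first component $\phi_t(z,\vp)$ of its flow is symplectic in $z$.

\subsection{Analytic setting}
By a {\em polynomial} on $U\times\TT^\ell$ we mean a real polynomial in $z$, $\cos2\pi\vp_j$ and $\sin2\pi\vp_j$. Perturbations are taken in a separable real Banach space $\cX$ of functions that are holomorphic on a fixed complex neighborhood of $U\times\TT^\ell$ and real on $U\times\TT^\ell$. We only assume that $\cX$ contains the polynomials and that convergence in $\cX$ implies locally uniform convergence. If the neighborhood is bounded, the functions that are continuous on its closure, with the supremum norm, are an example.

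\begin{definition}\label{def:negl}
A subset of $\cX$ is {\em negligible} if it is covered by countably many closed sets $F_j$, each of which has Lebesgue measure zero in every translate of some finite-dimensional subspace $E_j\subset\cX$. A property holds for {\em typical} $h\in\cX$ if it holds outside a negligible set.
\end{definition}

Each $F_j$ is nowhere dense, and it is shy in the sense of \cite{HSY}. Hence a typical property holds on a set that is both residual and prevalent.

\subsection{Small divisors cohomological equations}
A vector $\nu\in\RR^D$ is {\em Diophantine} if there are $\gamma,\tau>0$ with $|k\cdot\nu|\ge\gamma|k|^{-\tau}$ for all $k\in\ZZ^D\setminus\{0\}$. Let $\partial_\nu$ be the derivative along $\nu$, and let $\Rop g$ be the zero-average solution of $\partial_\nu f=g-\aver g$. For Diophantine $\nu$, the operator $\Rop:\cA_\rho\to\cA_{\rho/2}$ is bounded, as one sees on Fourier coefficients.

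\section{Weakly whiskered invariant tori}\label{sec:tori}

Fix $0\le d<n$ with $D:=d+\ell\ge2$. Write $\vt=(\theta,\vp)\in\TT^d\times\TT^\ell$ and, for $\omega\in\RR^d$, put $\nu=(\omega,\alpha)$. A {\em torus of $H$ with frequency $\omega$} is a real-analytic map $K:\TT^D\to U$ such that each $K(\cdot,\vp)$ is an embedding and
\begin{equation}\label{eq:inv}
\partial_\nu K=X_H\circ K,
\end{equation}
where $X_H\circ K$ abbreviates $X_H(K(\theta,\vp),\vp)$. {\em Throughout the paper, tori are analytic and $\nu$ is Diophantine.} Tori with $d=0$ are called response tori; for them all blocks of size $d$ below are absent.

\subsection{Adapted frames}\label{sec:frames}
We use the geometry that underlies the parameterization method \cite{LGJV,FLS,FHM}. Along the torus we write $\Omega$ for $\Omega\circ K$, and we put $\Phi_t(\vt)=\Dif_z\phi_t(K(\vt),\vp)$ and $L=\Dif_\theta K$. By \eqref{eq:inv}, $\Phi_t(\vt)L(\vt)=L(\vt+t\nu)$. The matrix $L^\top\Omega L$ is therefore invariant under translation by $t\nu$, and so it is constant. Its average vanishes by exactness, hence $L^\top\Omega L=0$.

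Let $\hat N=\Omega^\top L(L^\top\Omega\Omega^\top L)^{-1}$, so that $L^\top\Omega\hat N=\Id$ and $L^\top\hat N=0$. Every vector $v$ based at $K(\vt)$ splits as
\[
v=Lv^1+v^2+\hat Nv^3,\qquad v^1=(L^\top L)^{-1}L^\top v,\quad v^3=L^\top\Omega v .
\]
Here $v^2=:\Pi v$ lies in the {\em normal bundle} $\cW=\ker L^\top\cap\ker L^\top\Omega$, of rank $2(n-d)$. Both $\operatorname{range}L$ and $\ker L^\top\Omega$ are invariant under $\Phi_t$, and $\cW$ is isomorphic to their quotient. Hence $\Pi(\vt+t\nu)\Phi_t(\vt)$ is a symplectic cocycle on $\cW$, the {\em normal cocycle}.

The linearization of \eqref{eq:inv} is the operator $\cD v=\partial_\nu v-(\Dif_zX_H\circ K)v$.

\begin{definition}
A torus is {\em weakly whiskered} if its normal cocycle has no zero Lyapunov exponent. It is {\em whiskered} if this cocycle is uniformly hyperbolic, and {\em non-uniformly whiskered} if it is weakly whiskered but not whiskered. A whiskered torus is {\em non-degenerate} if the only real-analytic solutions of $\cD v=0$ are $v=Lc$ with $c\in\RR^d$.
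\end{definition}

\begin{remark}
These are the usual notions. The stable and unstable bundles in $\cW$ lift, by an exponentially convergent integral, to analytic bundles invariant under $\Phi_t$, whose symplectic complement is the center bundle. Non-degeneracy amounts to the invertibility of the averaged torsion. If $n-d=1$, a scalar cohomological equation gives the parameterization $W$ and the constant rate $\lambda$ used in \cite{FHM}, on a double cover if the stable bundle is not orientable.
\end{remark}

\subsection{The flow map}\label{sec:flowmap}
The bundle $\cW$ may be non-trivial. We extend the normal cocycle to the trivial bundle by adding a uniform contraction:
\begin{equation}\label{eq:Theta}
\Theta_t(\vt)v=\Pi(\vt+t\nu)\Phi_t(\vt)v^2+e^{-t}\big(L(\vt+t\nu)v^1+\hat N(\vt+t\nu)v^3\big).
\end{equation}
Following \cite{FHM}, we then remove one angle. Let $m=D-1$ and $T=1/|\nu_D|$, and write $T\nu=(\beta,\pm1)$. There is $\gamma'>0$ such that
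\begin{equation}\label{eq:dio}
\operatorname{dist}(k\cdot\beta,\ZZ)\ge\gamma'|k|^{-\tau},\qquad k\in\ZZ^m\setminus\{0\}.
\end{equation}
The map $A(x)=\Theta_T(x,0)$ is a real-analytic cocycle over the rotation of $\TT^m$ by $\beta$. It has no zero exponent exactly when $K$ is weakly whiskered, and it is uniformly hyperbolic exactly when $K$ is whiskered.

For a cocycle $A$ without zero exponents and $m=1$, let $\Lambda(y)$ be the sum of the positive exponents of $A(\cdot+iy)$. The {\em acceleration} \cite{Avila,AJS} of $A$, and of the corresponding torus, is
\[
\kappa=\frac1{2\pi}\Lambda'(0^+).
\]
By Theorem \ref{thm:linear}, it is a positive integer for a non-uniformly whiskered torus.

\subsection{The main theorems}

\begin{theorem}[Typical weakly whiskered tori are whiskered]\label{thm:main}
Let $H_\mu(z,\vp)$ be real-analytic in $(\mu,z,\vp)$, where $\mu$ ranges over an open subset of $\RR^r$, $r\ge0$.
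\begin{itemize}
\item[$i)$] Let $D\ge3$. For typical $h\in\cX$, every weakly whiskered torus of $H_\mu+h$ is whiskered, simultaneously for all $\mu$ and all $\omega$ with $(\omega,\alpha)$ Diophantine.
\item[$ii)$] Let $D=2$ and fix $\omega$. For typical $h\in\cX$ and all $\mu$, every non-uniformly whiskered torus of $H_\mu+h$ with frequency $\omega$ satisfies $2\le2\kappa\le r$. In particular there is no such torus if $r\le1$.
\item[$iii)$] Let $D\ge2$ and $r=0$, and fix $\omega$. For typical $h\in\cX$, every weakly whiskered torus of $H+h$ with frequency $\omega$ is whiskered and non-degenerate.
\end{itemize}
\end{theorem}

\begin{corollary}[Breakdown by bundle merging]\label{cor:breakdown}
Let $n-d=1$ and $r=1$, and fix $\omega$. The following holds for typical $h\in\cX$. Let $K_j$ be whiskered tori of $H_{\mu_j}+h$ with frequency $\omega$, where $\mu_j$ converges to a point $\mu$ of the parameter set. Assume that their positive normal exponents are bounded away from zero, and that the minimal angle between their stable and unstable bundles in $\cW$ tends to zero. Then no subsequence of $K_j$ converges in $C^1$ to an analytic torus of $H_\mu+h$.
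\end{corollary}

By Montel's theorem, it follows that $\norm{K_j}_\rho\to\infty$ for every $\rho>0$, unless a limit of the $K_j$ meets the boundary of $U$ or fails to be an embedding. Here $\norm{K_j}_\rho=\infty$ if $K_j$ does not extend to the strip.

The next result shows that $2\kappa$ is the exact codimension for response tori. Let $\cC_\rho$ be the space of maps in $\cA_\rho$, of one angle, that are continuous on the closed strip.

\begin{theorem}[Persistence with counterterms]\label{thm:persist}
Let $d=0$ and $\ell=2$, and let $K$ be a non-uniformly whiskered torus of $H$. For every small $\rho>0$ there are a subspace $E\subset\cX$ of dimension $2\kappa$ and an analytic map $h\mapsto e(h)\in E$, defined near $0\in\cX$ and with $e(0)=0$, that have the following property. For small $h\in\cX$ and $e\in E$, the Hamiltonian $H+h+e$ has a torus $K'$ with $K'(\cdot,0)$ near $K(\cdot,0)$ in $\cC_\rho$ if and only if $e=e(h)$. This torus is unique and weakly whiskered, and $K'(\cdot,0)$ depends analytically on $h$. The set $\{e(h)=0\}$ is a submanifold of codimension $2\kappa$.
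\end{theorem}

\begin{remark}\label{rem:sharp}
Part $i)$ of Theorem \ref{thm:main} is false for $D=2$. The almost Mathieu cocycle, with supercritical coupling and energy in the spectrum, is non-uniformly hyperbolic and has acceleration one \cite{Avila}. It is homotopic to a constant, so its suspension is a trivial bundle over $\TT^2$. An analytic trivialization turns the suspension into the flow of a Hamiltonian $H$, quadratic in $z\in\RR^2$, for which $K=0$ has $\kappa=1$.

The rotation number of a linear Hamiltonian flow is continuous in the coefficients and locally constant at uniformly hyperbolic flows. For $H+s|z|^2$ it is not constant near $s=0$, since constancy on an interval implies uniform hyperbolicity \cite{JN}. Fix a small $s_0>0$. For every sufficiently small $h$, the rotation number then varies along the curve of tori of
\[
H+s|z|^2+h+e(s|z|^2+h),\qquad|s|\le s_0 .
\]
So one of these tori is non-uniformly whiskered. Thus the family with the three parameters $(s,e)$ has such a torus after every small perturbation.
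\end{remark}

\section{Obstructions in the cohomological equation of a cocycle}\label{sec:linear}

In this section $m\ge1$, $\beta$ satisfies \eqref{eq:dio}, and $A:\TT^m\to GL(N,\RR)$ is any real-analytic cocycle over the rotation by $\beta$ {\em without zero Lyapunov exponents}. Its iterates are $A_j(x)=A(x+(j-1)\beta)\cdots A(x)$ and $A_{-j}(x)=A_j(x-j\beta)^{-1}$.

For $Q\subset\RR^m$ let $\TT_Q=\{x\in\CC^m/\ZZ^m:\mathrm{Im}\,x\in Q\}$, with supremum norm $\norm\cdot_Q$. On the torus $\TT_y=\TT_{\{y\}}$ we use the average $\aver\cdot_y$ and the $L^2$ norm $\norm\cdot_{2,y}$. A {\em box} is a product of bounded open intervals. For a box $B$, let $\cO(B)$ be the Fr\'echet space of holomorphic maps $\TT_B\to\CC^N$. Trigonometric polynomials are dense in it.

The average over $\TT_y$ of a plurisubharmonic function is convex in $y$. Applying this to $\log\norm{\wedge^kA_j}$, we see that the sum of the $k$ largest exponents of $A$ on $\TT_y$ is convex, and hence continuous, in $y$. So there is a box $B_0\ni0$ such that $A$ is holomorphic and invertible near the closure of $\TT_{B_0}$ and has no zero exponent on any $\TT_y$, $y\in B_0$. All boxes below are contained in $B_0$. We call $y\in B_0$ {\em uniform} if $A$ is uniformly hyperbolic on $\TT_y$.

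For $|\zeta|=1$ define
\[
\Lop_\zeta v(x)=\zeta v(x+\beta)-A(x)v(x),\qquad\Lop=\Lop_1 .
\]
The space of {\em obstructions} $V(B)$ consists of the continuous linear functionals on $\cO(B)$ that vanish on $\Lop\,\cO(B)$. If $B'\subset B$, restriction has dense range, so we may regard $V(B')$ as a subspace of $V(B)$.

\begin{theorem}\label{thm:linear}
Let $B_\rho=(-\rho,\rho)^m$, with $\rho$ small enough. Then $\Lop$ is injective on $\cO(B_\rho)$, its range is closed, and
\[
\dim V(B_\rho)=\begin{cases}
0&\text{if $A$ is uniformly hyperbolic},\\
2\kappa&\text{if it is not and }m=1,\\
\infty&\text{if it is not and }m\ge2.
\end{cases}
\]
In the second case $\kappa$ is a positive integer.
\end{theorem}

We will use the following consequence of \cite[Theorem 1]{Furman}: over a uniquely ergodic base, a continuous invariant subbundle on which all exponents are negative is uniformly contracted. The same holds for positive exponents and backward iterates.

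\subsection{The measurable inverse}

\begin{lemma}\label{lem:green}
Let $y\in B_0$, and let $P^s,P^u$ be the Oseledets projections on $\TT_y$ associated with the negative and the positive exponents. Put $G_j=P^sA_{j+1}^{-1}$ for $j\le-1$ and $G_j=-P^uA_{j+1}^{-1}$ for $j\ge0$. Then $\sum_j\norm{G_j(x)}<\infty$ almost everywhere, and every continuous $v$ on $\TT_y$ satisfies
\begin{equation}\label{eq:green}
v(x)=\sum_{j\in\ZZ}\zeta^jG_j(x)\,(\Lop_\zeta v)(x+j\beta)\qquad\text{for almost every }x\in\TT_y .
\end{equation}
The set of uniform points is open. If $y$ is uniform, this series inverts $\Lop_\zeta$ on $C^0(\TT_y)$, on $L^2(\TT_y)$, and on $\cO(B)$ for all small boxes $B\ni y$.
\end{lemma}

\begin{proof}
By the Oseledets theorem, which includes the subexponential growth of $P^s$ and $P^u$ along orbits, $\norm{G_j(x)}$ decays exponentially in $|j|$ for almost every $x$. Let $g=\Lop_\zeta v$. Iterate the identity
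\[
v(x)=\zeta^{-1}\big(A(x-\beta)v(x-\beta)+g(x-\beta)\big)
\]
and apply $P^s(x)$. Likewise, iterate $v(x)=A(x)^{-1}(\zeta v(x+\beta)-g(x))$ and apply $P^u(x)$. The remainders tend to zero because $v$ is bounded, and the sum of the two series is \eqref{eq:green}.

A uniformly hyperbolic splitting is the fixed point of a contracting graph transform. It therefore persists for $A(\cdot+s)$, with $s\in\CC^m$ small, and depends holomorphically on $s$. Thus, near a uniform torus, the $G_j$ are holomorphic and decay at a uniform exponential rate. The series then converges in each of the stated spaces, and telescoping shows that it is a two-sided inverse.
\end{proof}

\subsection{A division estimate}
For non-uniform $y$, the sum $\sum_j\norm{G_j}$ is only known to be finite almost everywhere. We show that this is enough to bound holomorphic solutions. The first step is the Fourier estimate for almost invariant subharmonic functions, which goes back to Bourgain and Goldstein \cite{BG}. We include the proof since we need the dependence on the width.

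\begin{lemma}\label{lem:osc}
Let $Q$ be the closed cube with center $y$ and side $2\delta$. Let $u$ be smooth and plurisubharmonic near $\TT_Q$, with $0\le u\le M$ and $|u(\cdot+\beta)-u|\le C_0$ on $\TT_Q$. Then, for every integer $J\ge1$,
\[
\norm{u-\aver u_y}_{2,y}\le C\Big(C_0J^\tau+\frac M{\delta\sqrt J}\Big),
\]
where $C$ depends only on $m,\gamma',\tau$.
\end{lemma}

\begin{proof}
By \eqref{eq:dio} and Parseval's identity for $u(\cdot+\beta)-u$, the modes with $0<\max_i|k_i|\le J$ have total norm at most $CC_0J^\tau$.

Now freeze all variables except $x_i$. Let $c_k(t)$, $|t|\le\delta$, be the $k$-th Fourier coefficient of $u$ with respect to $\mathrm{Re}\,x_i$ at $\mathrm{Im}\,x_i=y_i+t$. Since the Laplacian in $x_i$ is non-negative, $|c_k''-4\pi^2k^2c_k|\le c_0''$. The function $c_0$ is convex with values in $[0,M]$, so $\int_{-\delta/2}^{\delta/2}c_0''\le4M/\delta$. For $k\ne0$, the Dirichlet Green function of $-\partial_t^2+4\pi^2k^2$ on this interval is at most $1/(4\pi|k|)$. Adding the contribution of the boundary values, we get
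\[
|c_k(0)|\le\frac M{\pi|k|\delta}+\frac M{\cosh(\pi|k|\delta)}\le\frac M{|k|\delta}.
\]
Integrating in the remaining variables, the modes with $|k_i|>J$ have squared norm at most $2M^2/(\delta^2J)$. It remains to sum over $i$.
\end{proof}

\begin{lemma}\label{lem:div}
For every box $B$ and compact $Q\subset B$ there are a compact $Q'\subset B$ and a constant $C$ such that
\begin{equation}\label{eq:div}
\norm v_Q\le C\norm{\Lop_\zeta v}_{Q'}\qquad\text{for all }v\in\cO(B),\ |\zeta|=1 .
\end{equation}
In particular, $\Lop_\zeta$ is injective on $\cO(B)$ and has closed range.
\end{lemma}

\begin{proof}
We may assume that $Q$ is a closed box. Let $Q_t$ be its closed $t$-neighborhood in the maximum norm, and fix $t_*<1/2$ with $Q':=Q_{t_*}\subset B$. By homogeneity, it suffices to bound $\norm v_Q$ when $\norm{\Lop_\zeta v}_{Q'}\le1$.

For each $y$, choose $c(y)<\infty$ such that $\sum_j\norm{G_j}\le c(y)$ on a subset of $\TT_y$ of measure at least $1/2$. For $c\in\mathbb N$, let $R_c$ be the set of $t\in(0,t_*)$ such that $c(y)\le c$ at all vertices of $Q_t$. These sets cover $(0,t_*)$. By Baire's theorem some $R_c$ is dense in an interval $[t_0,t_1]\subset(0,t_*)$ with $t_0<t_1$. These choices do not depend on $v$ or $\zeta$, and neither will the constants below.

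The function $u=\log(1+|v|^2)$ is smooth, non-negative and plurisubharmonic. On $\TT_{Q'}$ we have
\[
|v(x+\beta)|\le\norm{A}_{Q'}|v(x)|+1,\qquad|v(x)|\le\norm{A^{-1}}_{Q'}\big(|v(x+\beta)|+1\big),
\]
so $|u(\cdot+\beta)-u|\le C$ there. Let $M(t)$ be the maximum of $u$ on $\TT_{Q_t}$.

Given $t_0\le s<s'\le t_1$, put $\delta=(s'-s)/3$ and choose $t\in R_c\cap(s+\delta,s'-\delta)$. If $y$ is a vertex of $Q_t$, then \eqref{eq:green} gives $u\le\log(1+c^2)$ on at least half of $\TT_y$. Hence, by Lemma \ref{lem:osc},
\[
\aver u_y\le\log(1+c^2)+\sqrt2\,\norm{u-\aver u_y}_{2,y}\le C\Big(J^\tau+\frac{M(s')}{\delta\sqrt J}\Big).
\]
By convexity the last bound holds for all $y\in Q_t$. The submean inequality on polydiscs of radius $\delta$, together with $u\ge0$, now yields
\[
M(s)\le C\delta^{-m}\Big(J^\tau+\frac{M(s')}{\delta\sqrt J}\Big).
\]
Let $b=m+2\tau(m+1)$ and $\eps=2^{-b-1}$. Taking $J=\lceil(C\eps^{-1}\delta^{-m-1})^2\rceil$, we obtain
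\[
M(s)\le\eps M(s')+C(s'-s)^{-b}.
\]
We apply this along $s_j=t_1-2^{-j}(t_1-t_0)$. Since $M(t_1)<\infty$, we have $\eps^jM(s_j)\to0$, and therefore $M(t_0)\le C\sum_j(\eps2^b)^j\le C$. This bounds $\norm v_Q$.
\end{proof}

\subsection{Absence of obstructions}

\begin{lemma}\label{lem:zero}
If $V(B)=0$, then every point of $B$ is uniform.
\end{lemma}

\begin{proof}
The range of $\Lop$ is dense by the Hahn--Banach theorem and closed by Lemma \ref{lem:div}. So $\Lop$ is onto. Multiplication by $e^{2\pi ik\cdot x}$ conjugates $\Lop$ to $\Lop_\zeta$ with $\zeta=e^{2\pi ik\cdot\beta}$. For this dense set of $\zeta$ there is, therefore, a holomorphic matrix $R_\zeta$ on $\TT_B$ with $\Lop_\zeta R_\zeta=\Id$.

By \eqref{eq:div}, the $R_\zeta$ are locally bounded, uniformly in $\zeta$. Since
\[
\Lop_\zeta(R_\zeta-R_{\zeta'})=(\zeta'-\zeta)R_{\zeta'}(\cdot+\beta),
\]
the same estimate shows that they are Lipschitz in $\zeta$, uniformly on compact sets. So $R_\zeta$ extends continuously to all $|\zeta|=1$, and still solves $\Lop_\zeta R_\zeta=\Id$.

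By \eqref{eq:green}, $R_\zeta=\sum_j\zeta^jG_j$ almost everywhere on each $\TT_y$. Consequently the mean of $\zeta R_\zeta$ over the unit circle is a holomorphic matrix that equals $G_{-1}=P^s$ almost everywhere on each $\TT_y$. By continuity it is an invariant projection everywhere. The exponents are negative on its range and positive on its kernel, so the splitting is uniformly hyperbolic by \cite{Furman}.
\end{proof}

\begin{lemma}\label{lem:dense}
If $\dim V(B)<\infty$, then the uniform points are dense in $B$.
\end{lemma}

\begin{proof}
Inside any given box in $B$, choose a box $B'$ that minimizes $\dim V(B')$. Then $V(B'')=V(B')$ for every box $B''\subset B'$. By Lemma \ref{lem:zero}, it is enough to show that $V(B')=0$.

Let $\psi\in V(B')$, and define row vectors $\psi_k$ by $\psi_kw=\psi(e^{2\pi ik\cdot x}w)$ for $w\in\CC^N$. Since $\psi\in V(B'')$,
\[
|\psi_k|\le C(B'')\sup_{y'\in B''}e^{-2\pi k\cdot y'}.
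\]
Let $y$ be the center of $B'$. For small $\eps$, we use the $2^m$ boxes $B''$ defined by $\eps<\pm(y_i'-y_i)<2\eps$, with the signs chosen as those of the $k_i$. This gives $|\psi_k|\le Ce^{-2\pi k\cdot y-2\pi\eps\sum|k_i|}$. Thus $f(x)=\sum_k\psi_ke^{-2\pi ik\cdot x}$ is continuous on $\TT_y$, and $\psi(v)=\aver{fv}_y$.

The condition $\psi\circ\Lop=0$ reads $f(x-\beta)=f(x)A(x)$. Hence $f(x-\beta)=f(x+(j-1)\beta)A_j(x)$ for all $j\in\ZZ$. As $f$ is bounded, letting $j\to\pm\infty$ shows that $f(x-\beta)$ vanishes on both Oseledets spaces for almost every $x$. So $f=0$ and $\psi=0$.
\end{proof}

\subsection{The equation between two uniform tori}
Let $y^-,y^+\in B$ be uniform points that differ in only one coordinate, say the first, with $y_1^-<y_1^+$. Let $\cH$ be the Hilbert space of Fourier series $v=\sum v_ke^{2\pi ik\cdot x}$ with
\[
\norm v_\cH^2=\norm v_{2,y^-}^2+\norm v_{2,y^+}^2=\sum_k|v_k|^2\big(e^{-4\pi k\cdot y^-}+e^{-4\pi k\cdot y^+}\big)<\infty .
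\]
It contains $\cO(B)$ continuously and densely. Each $\Lop_\zeta$ extends to a bounded operator on $\cH$. This operator is bounded below, because $\Lop_\zeta$ is invertible on both spaces $L^2(\TT_{y^\pm})$. The orthogonal projection onto $(\Lop_\zeta\cH)^\perp$ is therefore
\[
P_\zeta=\Id-\Lop_\zeta(\Lop_\zeta^*\Lop_\zeta)^{-1}\Lop_\zeta^*,
\]
and it is norm continuous in $\zeta$. The scalar product embeds the range of $P_1$ in $V(B)$, so $\operatorname{rank}P_1\le\dim V(B)$.

\begin{lemma}\label{lem:wall}
If $m\ge2$ and $\dim V(B)<\infty$, then every point of the segment $[y^-,y^+]$ is uniform.
\end{lemma}

\begin{proof}
Let $y_2$ be the common second coordinate of $y^\pm$. Multiplication by $e^{2\pi i(x_2-iy_2)}$ is a unitary operator $S$ on $\cH$, and $S^j\to0$ weakly. With $\zeta=e^{2\pi i\beta_2}$ we have $S^{-j}\Lop S^j=\Lop_{\zeta^j}$, and hence $S^{-j}P_1S^j=P_{\zeta^j}$. Let $j\to\infty$ along a sequence with $\zeta^j\to1$. The right-hand side tends to $P_1$ in norm. The left-hand side tends to zero strongly, because $P_1$ has finite rank. Thus $P_1=0$, and $\Lop$ maps $\cH$ onto $\cH$.

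Let $g$ be a trigonometric polynomial, and let $v\in\cH$ solve $\Lop v=g$. The traces of $v$ are the unique $L^2$ solutions on $\TT_{y^\pm}$. By Lemma \ref{lem:green}, they extend holomorphically to neighborhoods that do not depend on $g$. So $|v_k|\le Ce^{2\pi k\cdot y}$ for all $y$ in two congruent cubes centered at $y^\pm$. The inequality then holds in the convex hull $B'$ of these cubes, which is a box containing the segment. Hence $v\in\cO(B')$. This proves that $V(B')=0$, and Lemma \ref{lem:zero} applies.
\end{proof}

\begin{lemma}\label{lem:index}
If $m=1$, then the numbers $\Lambda'(y^\pm)/2\pi$ are integers, and
\[
\operatorname{rank}P_1=\frac1{2\pi}\big(\Lambda'(y^+)-\Lambda'(y^-)\big).
\]
\end{lemma}

\begin{proof}
Split $\cH=\cH_+\oplus\cH_-$ into the modes $k\ge0$ and $k<0$. The off-diagonal blocks of $\Lop$ are compact: they have finite rank when $A$ is a trigonometric polynomial, and $A$ is a uniform limit of trigonometric polynomials on both circles. On $\cH_\pm$, the norm is equivalent to $\norm\cdot_{2,y^\mp}$. So the diagonal blocks are the compressions of the invertible operators $\Lop$ on $L^2(\TT_{y^\mp})$ to the corresponding modes.

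We recall the index theory of Toeplitz operators \cite{BoSi}. Among the operators that commute modulo compact operators with the projection onto $k\ge0$, the compression of an invertible one is Fredholm. Its index is additive under products and invariant under homotopies. For multiplication by a continuous invertible matrix $F$, the index is $\mp\operatorname{wind}\det F$ on the modes of $\cH_\pm$.

Complex vector bundles over a circle are trivial. Near each of the two circles there is, therefore, a holomorphic frame $F$ with $F(x+\beta)^{-1}A(x)F(x)=\operatorname{diag}(A^s,A^u)$. If $\Sigma$ denotes the shift by $\beta$, then
\[
\Lop=F(\cdot+\beta)\operatorname{diag}(\Sigma-A^s,\Sigma-A^u)F^{-1}.
\]
The contributions of the outer factors cancel. The middle one is homotopic to $\operatorname{diag}(\Sigma,-A^u)$ through the invertible operators $\operatorname{diag}(\Sigma-tA^s,t\Sigma-A^u)$, $0\le t\le1$. The compressions of $\Sigma$ are invertible. Hence $\Lop$ is Fredholm on $\cH$ with index $w^+-w^-$, where $w^\pm$ is the winding number of $\det A^u$ on $\TT_{y^\pm}$.

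Finally, $\Lambda(y)=\aver{\log|\det A^u|}_y$ near $y^\pm$, so $\Lambda'(y^\pm)=-2\pi w^\pm$. As $\Lop$ is injective, $\operatorname{rank}P_1=w^--w^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Injectivity and the closed range are in Lemma \ref{lem:div}. The uniformly hyperbolic case follows from Lemma \ref{lem:green}. Assume from now on that $0$ is not uniform.

Let $m\ge2$, and suppose that $\dim V(B_\rho)<\infty$. The uniform points are open and dense in $B_\rho$, by Lemmas \ref{lem:green} and \ref{lem:dense}. So there is $y\in(-\rho/2,0)^m$ such that all $2^m$ points of $y+\{0,\rho/2\}^m$ are uniform. Applying Lemma \ref{lem:wall} in one coordinate after another, the whole cube with these vertices is uniform. This cube contains $0$, a contradiction.

Let $m=1$. By \cite{Furman}, there are exponents of both signs; let $k$ be the number of positive ones. Theorems 1.2 and 1.3 of \cite{AJS} state that, for all small $y\ne0$, the sum of the $k$ largest exponents is affine near $y$, and that this implies a dominated splitting on $\TT_y$ when there is a gap after the $k$-th exponent. By \cite{Furman} again, these $y$ are uniform. Since $A$ is real, $\Lambda$ is even. Hence $\Lambda(y)=\Lambda(0)+2\pi\kappa|y|$ for $|y|<\rho$.

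Apply Lemma \ref{lem:index} with $y^\pm=\pm y$, $0<y<\rho$. It shows that $\kappa$ is an integer, and that the obstructions which are bounded in the corresponding norm $\norm\cdot_\cH$ form a space of dimension $2\kappa$. These spaces increase with $y$, and every element of $V(B_\rho)$ belongs to one of them. So $\dim V(B_\rho)=2\kappa$, which is positive by Lemma \ref{lem:zero}.
\end{proof}

\section{The linearized equation for the torus}\label{sec:lineq}

In this section $K$ is a weakly whiskered torus of a Hamiltonian $H$, and $A$ is the cocycle of Section \ref{sec:flowmap}. Each statement holds for all sufficiently small $\rho>0$, with constants depending on $H$, $K$ and $\rho$.

\subsection{The normal equation}
The cocycle \eqref{eq:Theta} is the fundamental solution of the operator
\[
\hD v=L(\partial_\nu v^1+v^1)+\Pi\cD v^2+\hat N(\partial_\nu v^3+v^3),
\]
which differs from $\partial_\nu$ by multiplication by an analytic matrix. Variation of constants gives
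\begin{equation}\label{eq:duhamel}
\Lop\big(w(\cdot,0)\big)=\cJ\hD w,\qquad\cJ g(x):=\int_0^T(\Theta_{T-t}\,g)\big((x,0)+t\nu\big)\,dt .
\end{equation}

\begin{lemma}\label{lem:normal}
There is $\rho'\in(0,\rho)$ such that $\norm w_{\rho'}\le C\norm{\hD w}_\rho$ for all $w$ holomorphic on $\TT^D_\rho$. Moreover, for every non-zero $\psi\in V(B_\rho)$ there is a real trigonometric polynomial $g$ with $\psi(\cJ\Pi g)\ne0$.
\end{lemma}

\begin{proof}
By \eqref{eq:duhamel} and Lemma \ref{lem:div}, $|w(x,0)|\le C\norm{\hD w}_\rho$ for $x\in\TT^m_{\rho/2}$. If $\rho'$ is small, every point of $\TT^D_{\rho'}$ has the form $(x,0)+t\nu$, with such an $x$ and a bounded complex $t$. The segment joining it to $(x,0)$ stays in $\TT^D_\rho$. Variation of constants along this segment proves the estimate.

The functional $\psi\circ\cJ$ is continuous on the space of functions that are continuous on $\overline{\TT^m_\rho}\times\TT$ and holomorphic in the first $m$ variables. Choose a trigonometric polynomial $f$ with $\psi(f)\ne0$, and a continuous function $\chi$ with integral one and compact support in $(0,T)$. The formula
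\[
g\big((x,0)+t\nu\big)=\chi(t)\,\Theta_{T-t}\big((x,0)+t\nu\big)^{-1}f(x),\qquad0\le t<T,
\]
defines an element of that space with $\cJ g=f$. Its Fej\'er means converge uniformly. So $\psi(\cJ g)\ne0$ also for some trigonometric polynomial $g$, which we may take real.

Finally, $\partial_\nu+1$ is invertible on $\cA_\rho$, with inverse $f\mapsto\int_0^\infty e^{-t}f(\cdot-t\nu)\,dt$. Hence $g-\Pi g=Lg^1+\hat Ng^3$ lies in the range of $\hD$, where $\psi\circ\cJ$ vanishes by \eqref{eq:duhamel}.
\end{proof}

\subsection{The full equation}
The invariance of $L$ and the symplecticity of $\Phi_t$ imply that $\cD(Lv^1)=L\partial_\nu v^1$ and $(\cD v)^3=\partial_\nu v^3$. By Leibniz's rule, the equation $\cD v=g$ takes the triangular form
\begin{equation}\label{eq:tri}
\begin{aligned}
\partial_\nu v^1+S_{12}v^2+S_{13}v^3&=g^1,\\
\hD v^2+S_{23}v^3&=g^2,\\
\partial_\nu v^3&=g^3,
\end{aligned}
\end{equation}
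with analytic matrices $S_{ij}$. Let $\cG$ be the space of maps $Lc+\Pi g$, where $c\in\RR^d$ and $g$ is a real trigonometric polynomial.

\begin{lemma}\label{lem:full}
Every $v\in\cA_{2\rho}$ satisfies
\begin{equation}\label{eq:apriori}
\norm{v-L\aver{v^1}}_0\le C\big(\norm{\cD v}_\rho+|\aver{v^3}|\big).
\end{equation}
For each integer $q$ with $0\le q\le\dim V(B_{\rho/2})$ there is a bounded linear map $\Xi:\cA_\rho\times\RR^d\to\RR^{d+q}$ such that $\Xi(\cG\times\{0\})=\RR^{d+q}$ and
\begin{equation}\label{eq:Xi}
\Xi\big(\cD v,\aver{v^3}\big)=0\qquad\text{for all }v\in\cA_{2\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g=\cD v$, and read \eqref{eq:tri} from the bottom up. The identity $v^3=\aver{v^3}+\Rop g^3$ bounds $\norm{v^3}_{\rho/2}$ by the right-hand side of \eqref{eq:apriori}. Lemma \ref{lem:normal}, applied with $\rho/2$, then bounds $\norm{v^2}_{\rho'}$. Lastly, $v^1-\aver{v^1}=\Rop(g^1-S_{12}v^2-S_{13}v^3)$. This proves \eqref{eq:apriori}.

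By Lemma \ref{lem:normal}, the map $\hD w\mapsto\aver{S_{12}w}$, for $w\in\cA_\rho$, is well defined and bounded in the norm of $\cA_{\rho/2}$. By the Hahn--Banach theorem it extends to a bounded map $\Gamma:\cA_{\rho/2}\to\RR^d$. Since $A$ is real, $V(B_{\rho/2})$ is invariant under complex conjugation. So it contains $q$ independent elements $\psi_1,\dots,\psi_q$ that are real on real maps. Given $(g,p)\in\cA_\rho\times\RR^d$, put $b=p+\Rop g^3$ and $f=g^2-S_{23}b$, and define
\[
\Xi(g,p)=\big(\aver{g^1-S_{13}b}-\Gamma f,\ \psi_1(\cJ f),\dots,\psi_q(\cJ f)\big).
\]
If $(g,p)=(\cD v,\aver{v^3})$, then $b=v^3$ and $f=\hD v^2$. The first block vanishes by averaging the first equation of \eqref{eq:tri}, and the others vanish by \eqref{eq:duhamel}.

On $\cG$ we have $\Xi(Lc+\Pi g,0)=\big(c-\Gamma\Pi g,\ (\psi_i(\cJ\Pi g))_i\big)$. By Lemma \ref{lem:normal}, the last $q$ components take all values as $g$ varies. The first $d$ are then adjusted with $c$.
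\end{proof}

\subsection{Hamiltonian perturbations}
We now check that all the obstructions are seen by perturbations of the Hamiltonian.

\begin{lemma}\label{lem:runge}
The closure in $\cA_\rho$ of $\{X_h\circ K:h\text{ a polynomial}\}$ contains $\cG$.
\end{lemma}

\begin{proof}
The set $\mathcal K=\{(K(\theta,\vp),\vp)\}$ is a compact analytic submanifold. A tubular neighborhood provides an analytic map $\theta(z,\vp)$ near $\mathcal K$ with $\theta(K(\theta,\vp),\vp)=\theta$. For $g\in\cG$ define
\[
h_g(z,\vp)=(\Omega g)(\vt)^\top\big(z-K(\vt)\big),\qquad\vt=(\theta(z,\vp),\vp).
\]
Since $L^\top\Omega g=0$, on $\mathcal K$ we have $\Dif_zh_g=(\Omega g)^\top(\Id-L\,\Dif_z\theta)=(\Omega g)^\top$. That is, $X_{h_g}\circ K=g$.

The elements of $\cG$ are holomorphic in a common strip. In the variables $(z,\cos2\pi\vp,\sin2\pi\vp)$, all $h_g$ therefore extend holomorphically to a common neighborhood of $\mathcal K$ in $\CC^{2n+2\ell}$. A compact subset of $\RR^{2n+2\ell}$ is polynomially convex, and so it has arbitrarily small polynomially convex compact neighborhoods. By the Oka--Weil theorem \cite[Section 2.7]{Hormander}, each $h_g$ is a uniform limit of polynomials on one such neighborhood, independent of $g$. Taking the neighborhood invariant under conjugation, we may assume that the polynomials are real. For small $\rho$, the image of $\overline{\TT^D_\rho}$ lies in its interior, where the derivatives converge as well.
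\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We first show that, near a weakly whiskered torus, the data of all tori with common analytic bounds are tangent to the kernel of the obstructions. A covering argument then turns this tangency into negligibility. No uniformity with respect to the reference torus is needed.

\subsection{Comparison of nearby tori}
Let $j\ge1$ be an integer, $Y$ a $2n\times d$ matrix of real trigonometric polynomials with rational coefficients, and $c\in\mathbb Q^d$. Let $\cZ(j,Y,c)$ be the set of $\fz=(h,\mu,\omega,K)$ such that $K$ is a torus of $H_\mu+h$ with frequency $\omega$, and
\[
\norm K_{1/j}\le j,\qquad\aver{Y^\top K}=c,\qquad\det\aver{Y^\top\Dif_\theta K}\ne0 .
\]
With the norm $\norm\cdot_0$ for $K$, this is a separable metric space.

Every torus belongs to one of these countably many classes after a translation of $\theta$. Indeed, if $Y$ is close to $\Dif_\theta K$, then $\theta_0\mapsto\aver{Y^\top K(\cdot+\theta_0,\cdot)}$ is a local diffeomorphism at $0$, and so it takes a rational value nearby.

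Define the actions of $K$ and the data of $\fz$ by
\[
I(K)=-\aver{\Dif_\theta K^\top a\circ K}\in\RR^d,\qquad\xi(\fz)=(h,\mu,\omega,I(K)).
\]
By \eqref{eq:three} and Cauchy estimates, $\xi$ is continuous on each class. We write $\Delta\xi=\xi(\fz')-\xi(\fz)=(\Delta h,\Delta\mu,\Delta\omega,\Delta I)$, and we give product spaces the sum of the norms.

\begin{lemma}\label{lem:tangent}
Let $\fz\in\cZ(j,Y,c)$ have a weakly whiskered torus $K$. Let $\rho$ be small, and let $\Xi$ be given by Lemma \ref{lem:full}. Define
\begin{align*}
g(\Delta\xi)&=X_{\Delta h}\circ K+X_{\Dif_\mu H_\mu\Delta\mu}\circ K-L\Delta\omega,\\
\Psi(\Delta\xi)&=\Xi\big(g(\Delta\xi),\Delta I\big).
\end{align*}
Then $\Psi$ is a bounded linear map, its restriction to $\cX$ is onto $\RR^{d+q}$, and $|\Psi(\Delta\xi)|\le C|\Delta\xi|^{3/2}$ for all $\fz'\in\cZ(j,Y,c)$ near $\fz$.
\end{lemma}

\begin{proof}
Boundedness follows from the assumptions on $\cX$ and Cauchy estimates. By Lemmas \ref{lem:full} and \ref{lem:runge}, $\Psi(\cX)$ is a dense subspace of $\RR^{d+q}$, so it is the whole space.

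Take $\rho\le1/(8j)$, small enough for all vector fields involved to be holomorphic near the image of $\overline{\TT^D_{2\rho}}$. Let $v=K'-K$, with $\norm v_0\le1$. By \eqref{eq:three},
\begin{equation}\label{eq:interp}
\norm v_{2\rho}\le C\norm v_0^{3/4}.
\end{equation}
Subtract the invariance equations of $K'$ and $K$. Taylor's formula, and a Cauchy estimate for the term $\Dif_\theta v\,\Delta\omega$, give
\begin{equation}\label{eq:rem1}
\norm{\cD v-g(\Delta\xi)}_\rho\le C\big(\norm v_{2\rho}+|\Delta\xi|\big)^2
\end{equation}
for $\fz'$ near $\fz$. After an integration by parts, the differential of $I$ at $K$ is $v\mapsto\aver{L^\top(\Dif a^\top-\Dif a)v}=\aver{v^3}$. Hence
\begin{equation}\label{eq:rem2}
|\Delta I-\aver{v^3}|\le C\norm v_{2\rho}^2 .
\end{equation}
Since $\aver{Y^\top v}=0$ and $\aver{Y^\top L}$ is invertible, $|\aver{v^1}|\le C\norm{v-L\aver{v^1}}_0$. Combining this with \eqref{eq:apriori} and \eqref{eq:interp}--\eqref{eq:rem2}, we find
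\[
\norm v_0\le C\big(|\Delta\xi|+\norm v_0^{3/2}\big).
\]
For $\fz'$ near $\fz$ the last term can be absorbed, and $\norm v_0\le C|\Delta\xi|$. The right-hand sides of \eqref{eq:rem1} and \eqref{eq:rem2} are then at most $C|\Delta\xi|^{3/2}$. The conclusion follows from \eqref{eq:Xi}.
\end{proof}

\subsection{A criterion for negligibility}
The following lemma is a variant of the elementary case of Sard's theorem.

\begin{lemma}\label{lem:sard}
Let $\cZ$ be a separable metric space, let $\xi=(h,\eta):\cZ\to\cX\times\RR^s$ be continuous, and let $p\ge s$. Suppose that for each $\fz\in\cZ$ there is a bounded linear map
\[
\Psi(\Delta h,\Delta\eta)=\Psi_1\Delta h+\Psi_2\Delta\eta\in\RR^p,
\]
with $\Psi_1$ onto and $\Psi_2$ not onto, such that $|\Psi(\Delta\xi)|\le C|\Delta\xi|^{3/2}$ for all $\fz'$ near $\fz$. The constant may depend on $\fz$. Then $h(\cZ)$ is negligible.
\end{lemma}

\begin{proof}
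For each $\fz$, choose a $p$-dimensional subspace $E$ on which $\Psi_1$ is injective, spanned by vectors of a fixed countable dense subset of $\cX$. Then choose an integer $M$ such that
\begin{equation}\label{eq:cone}
\norm\Psi\le M,\qquad|e|\le M|\Psi_1e|\ \ (e\in E),\qquad|\Psi(\Delta\xi)|\le M|\Delta\xi|^{3/2},
\end{equation}
the last inequality holding whenever $\operatorname{dist}(\fz,\fz')<1/M$. There are countably many pairs $(E,M)$. We may thus divide $\cZ$ into countably many pieces, each with a common pair $(E,M)$, with diameter less than $1/M$, and with image under $\xi$ of diameter at most $1/(4M^4)$.

Let $Z$ be the closure of the image of one piece. At each point of $Z$ there is a map $\Psi$, with $\operatorname{rank}\Psi_2<p$, that satisfies \eqref{eq:cone} for the differences with all other points of $Z$. Indeed, these conditions pass to weak-$*$ limits. Since $Z$ is closed and bounded and $\RR^s$ has finite dimension, its projection $F$ to $\cX$ is closed. It remains to see that $F$ has measure zero in every translate $h_0+E$.

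Consider two points of $Z$ whose first components lie in $h_0+E$. By \eqref{eq:cone},
\[
|\Delta h|\le M^2|\Delta\eta|+M^2|\Delta\xi|^{3/2}\le M^2|\Delta\eta|+\tfrac12|\Delta\xi| ,
\]
and so $|\Delta\xi|\le C|\Delta\eta|$. By \eqref{eq:cone} again, $\Delta h$ is within $C|\Delta\eta|^{3/2}$ of the proper subspace $(\Psi_1|_E)^{-1}\Psi_2\RR^s$ of $E$.

Now cover the bounded set of values of $\eta$ by $C\eps^{-s}$ cubes of side $\eps$. The points $h\in h_0+E$ that correspond to one cube lie in a ball of radius $C\eps$, and within $C\eps^{3/2}$ of a hyperplane. Therefore the measure of $F\cap(h_0+E)$ is at most $C\eps^{-s}\eps^{p-1}\eps^{3/2}\le C\eps^{1/2}$, for every $\eps\in(0,1)$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to work in one class $\cZ(j,Y,c)$. In each case we apply Lemma \ref{lem:sard} to the subset $\cZ$ where the conclusion fails. The map $\Psi$ is that of Lemma \ref{lem:tangent}, and $p=d+q$.

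$i)$ Take $\eta=(\mu,\omega,I)$, so that $s=r+2d$. At a non-uniformly whiskered torus, Theorem \ref{thm:linear} allows any $q$. With $q=r+d+1$ we have $p=s+1$, and $\Psi_2$ cannot be onto.

$ii)$ We know from Theorem \ref{thm:linear} that $2\kappa\ge2$. Since $\omega$ is fixed, we take $\eta=(\mu,I)$ and $s=r+d$. If $2\kappa>r$, the same theorem allows $q=r+1$, and again $p=s+1$.

$iii)$ By $i)$ and $ii)$, only degenerate whiskered tori remain to be excluded. At such a torus there is a real-analytic $v$ with $\cD v=0$ and $v\ne L\aver{v^1}$. Take $\rho$ so small that $v\in\cA_{2\rho}$. By \eqref{eq:apriori}, $\aver{v^3}\ne0$; in particular $d\ge1$. Take $\eta=I$ and $q=0$, so that $p=s=d$. By \eqref{eq:Xi}, the square matrix $\Psi_2=\Xi(0,\cdot)$ annihilates $\aver{v^3}$. Hence it is not onto.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:breakdown}]
Take $h$ as in part $i)$ or $ii)$ of Theorem \ref{thm:main}. Suppose that a subsequence converges in $C^1$ to a torus $K$ of $H_\mu+h$. By \eqref{eq:Theta}, the corresponding cocycles converge uniformly. The largest exponent is upper semicontinuous, so $K$ has a positive normal exponent. The normal cocycle is symplectic of rank two, so the other exponent is negative. By the theorem, $K$ is whiskered. A uniformly hyperbolic splitting depends continuously on the cocycle. The angles are therefore bounded below along the subsequence, contrary to the hypothesis.
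\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
Here $\Theta_t=\Phi_t$ and $\Pi=\Id$. Let $\phi^h$ be the flow of $H+h$, and define
\[
\mathcal F(h,k)(x)=k(x+\beta)-\phi^h_T\big(k(x),(x,0)\big).
\]
For small $\rho$, this is an analytic map from a neighborhood of $(0,K(\cdot,0))$ in $\cX\times\cC_\rho$ to $\cC_\rho$. Its zeros correspond to tori through $K'((x,0)+t\nu)=\phi^h_t(k(x),(x,0))$. Its differential at the base point is
\[
(\Delta h,v)\mapsto\Lop v-\cJ(X_{\Delta h}\circ K).
\]

Let $\cH$ be the Hilbert space associated with $y^\pm=\pm\rho$. By the proof of Theorem \ref{thm:linear}, $\Lop\cH$ is the common kernel of the $2\kappa$-dimensional space $V(B_{2\rho})$. Suppose that $g\in\cC_\rho$ lies in this kernel, and write $g=\Lop v$ with $v\in\cH$. The two traces of $v$ are continuous, by Lemma \ref{lem:green}. So the Fej\'er means of $v$ converge uniformly on both circles, and hence on the strip. By uniqueness $v$ is real, and thus $v\in\cC_\rho$. Consequently $\Lop$ is injective on $\cC_\rho$, and its range is closed and has codimension $2\kappa$.

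By Lemmas \ref{lem:normal} and \ref{lem:runge}, no non-zero obstruction vanishes on all the maps $\cJ(X_h\circ K)$. So there is a $2\kappa$-dimensional space $E$ of polynomials such that the differential restricts to an isomorphism $E\times\cC_\rho\to\cC_\rho$. The analytic implicit function theorem solves $\mathcal F(h+e,k)=0$ uniquely for $(e,k)$ near the base point. Uniqueness gives $e(h)=-h$ for small $h\in E$, so $h\mapsto e(h)$ is a submersion near $0$. Finally, all Lyapunov exponents of analytic one-frequency cocycles are continuous \cite[Theorem 1.5]{AJS}. Hence the new tori are weakly whiskered.
\end{proof}

\begin{remark}
The experiments in \cite{HL06b,HL07,FH15} concern quasi-periodically forced maps. Consider an analytic family $(z,x)\mapsto(f_\mu(z,x)+h(x),x+\beta)$ with $\Dif_zf_\mu$ invertible, symplectic or not. Parts $i)$ and $ii)$ of Theorem \ref{thm:main} hold for its analytic invariant graphs, with $D=m+1$ and typical analytic forcing $h$. Indeed, the difference of two such graphs satisfies $\Lop v=\Delta h+\Dif_\mu f_\mu\Delta\mu$ up to quadratic terms. The proof of Lemma \ref{lem:tangent} then applies with \eqref{eq:div} in place of \eqref{eq:apriori} and with $\Xi=(\psi_1,\dots,\psi_q)$, and Lemma \ref{lem:sard} concludes.
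\end{remark}

\end{document}
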